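\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\D}{\mathsf D}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hZ}{\widehat Z}

\begin{document}

\title[The sharp mass--charge inequality]{The sharp mass--charge inequality for asymptotically AdS spin initial data sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete spin initial data set with an asymptotically anti--de Sitter end, satisfying the charged dominant energy condition, has at least the mass of the extremal Reissner--Nordstr\"om--AdS black hole of the same charge. The dimension $n\ge3$, the second fundamental form and the other ends are arbitrary, and a trapped boundary is allowed. This replaces $m\ge|Q|$ by the optimal bound, which grows like $|Q|^{n/(n-1)}$, and proves a conjecture of Cha and Khuri for purely electric data. For maximal data without boundary we characterize equality.
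\end{abstract}

\maketitle

\section{Introduction}

Witten's proof \cite{Wi} of the positive mass theorem was extended to charged data by Gibbons and Hull \cite{GH}. For asymptotically flat data the resulting inequality $m\ge|Q|$ is attained by extremal black holes; see \cite{HZ,Ra2} for recent work on the equality case.

With a negative cosmological constant, positivity of the mass on spin manifolds is due to Wang \cite{Wa}, Chru\'sciel--Herzlich \cite{CH} and Maerten \cite{Ma}. Raulot \cite{Ra} added an electric field in all dimensions. He proved that a charged energy--momentum is non-negative on a cone generated by Killing spinors. Averaging over the spinors, this gives $m\ge|Q|$.

This inequality is not attained by any static Reissner--Nordstr\"om--AdS black hole. The extremal one has a mass $\mathfrak m(|Q|)>|Q|$, and $\mathfrak m(|Q|)/|Q|\to\infty$ as $|Q|\to\infty$. Cha and Khuri \cite[Section 6]{CK} conjectured, in dimension three, that $m\ge\mathfrak m(|Q|)$. We prove this under the hypotheses of \cite[Theorems 1 and 2]{Ra}.

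The extremal black hole is not supersymmetric, and we replace Witten's equation by a nonlinear Dirac equation. The electric potential is taken to be an explicit function of the spinor, chosen so that the Schr\"odinger--Lichnerowicz formula becomes a sum of squares vanishing on the extremal solution. This settles the maximal case. In general we apply the formula on a warped Jang graph. The idea of matching the warping factor with the weight in a time-symmetric mass formula is due to Bray and Khuri \cite{BK}. We do not solve the resulting coupled system. We match the two functions in a finite-dimensional family and absorb the error in the Dirichlet energy of the spinor.

Several tools are borrowed. The capillarity term comes from \cite{SY}, the electric field on the graph from \cite{DK}, the boundary computation from \cite{Y}, and the modification of the data near a trapped boundary from \cite{AM}. Potentials that blow up are used in \cite{CZ,CW} to shield other ends, and are combined with capillarity in \cite{BW}. A different coupled deformation gives the uncharged AdS Penrose inequality in dimension three in \cite{OA}; we do not use it.

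We do not remove the spin assumption or treat magnetic fields. The inequalities of \cite{Ra} that involve angular momentum are complementary to ours.

\section{Definitions and statement of the results}

\subsection{Charged initial data sets}
We follow the conventions of \cite{Ra}. A charged initial data set consists of a smooth connected Riemannian manifold $(M^n,g)$, $n\ge3$, a symmetric two-tensor $K$ and a vector field $E$. Let $b=dr^2+\sinh^2r\,\check h$ be the hyperbolic metric. An end is \emph{asymptotically AdS} if in some chart, with $e=g-b$,
\[
|e|_b+|\nabla^be|_b+|K|_b+|E|_b=O(e^{-\tau r}),\qquad \tau>n/2 .
\]
Put
\[
2\mu=R_g+(\tr K)^2-|K|^2-(n-1)(n-2)|E|^2,\quad J=\dv K-d\tr K,\quad \varpi=(n-1)\dv E .
\]
The \emph{dominant energy condition} is
\begin{equation}\label{dec}
\mu+\tfrac{n(n-1)}2\ge\sqrt{|J|^2+\varpi^2}.
\end{equation}
We always assume that $e^r\big(\mu+\frac{n(n-1)}2\big)$ is integrable on the chosen end. A boundary component is \emph{future} (resp.\ \emph{past}) \emph{trapped} if $\theta_+\le0$ (resp.\ $\theta_-\le0$). Here $\theta_\pm=H\pm\tr_{\partial M}K$, and $H$ is computed with the normal pointing into $M$.

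\subsection{Mass and charge}
Let $S_r$ be the coordinate spheres and $\omega=|\mathbb S^{n-1}|$. With $V_{(0)}=\cosh r$ and $V_{(i)}=x^i\sinh r$, set
\begin{gather*}
m_{(i)}=\frac1{2(n-1)\omega}\lim_{r\to\infty}\oint_{S_r}\big(V_{(i)}(\dv_be-d\tr_be)-e(\nabla^bV_{(i)},\cdot)+(\tr_be)\,dV_{(i)}\big)(\partial_r),\\
Q=\frac1\omega\lim_{r\to\infty}\oint_{S_r}E_\nu .
\end{gather*}
Composing the chart with a hyperbolic isometry acts on $\mathbf m=(m_{(0)},\dots,m_{(n)})$ by a Lorentz transformation \cite{CH}. If $\mathbf m$ is future causal or zero, its Lorentzian length $m$ is the \emph{mass}.

\subsection{The sharp inequality}
For $a>0$ put
\begin{equation}\label{ext}
\Phi=\sqrt{1+\tfrac n{n-2}a^2},\qquad Q_a=\Phi a^{n-2},\qquad m_a=a^{n-2}+\tfrac{n-1}{n-2}a^n=\Phi Q_a-\tfrac{a^n}{n-2}.
\end{equation}
The function $V_a^2=1+\rho^2-2m_a\rho^{2-n}+Q_a^2\rho^{4-2n}$ has a double zero at $\rho=a$. The \emph{extremal Reissner--Nordstr\"om--AdS data} are
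\[
M=(a,\infty)\times\mathbb S^{n-1},\qquad g=V_a^{-2}d\rho^2+\rho^2\check h,\qquad K=0,\qquad E=\pm Q_a\rho^{1-n}V_a\partial_\rho .
\]
They are complete and spin, satisfy \eqref{dec}, and have mass $m_a$ and charge $\pm Q_a$. Define $\mathfrak m$ by $\mathfrak m(0)=0$ and $\mathfrak m(Q_a)=m_a$. Then $\mathfrak m(Q)>Q$ for $Q>0$, and $\mathfrak m(Q)$ is asymptotic to a multiple of $Q^{n/(n-1)}$ as $Q\to\infty$. For $n=3$,
\[
\mathfrak m(Q)=\tfrac1{3\sqrt6}\Big(\sqrt{1+12Q^2}+2\Big)\Big(\sqrt{1+12Q^2}-1\Big)^{1/2}.
\]

\begin{theorem}\label{main}
Let $(M^n,g,K,E)$, $n\ge3$, be a complete spin charged initial data set with at least one asymptotically AdS end, satisfying \eqref{dec}. Suppose that $\partial M$ is compact, possibly empty, and that each of its components is future or past trapped. Then $\mathbf m$ is future causal or zero, and
\[
m\ge\mathfrak m(|Q|).
\]
\end{theorem}

The extremal data show that this is optimal for every $Q$.

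\begin{theorem}\label{rigid}
Suppose in addition that $\partial M=\emptyset$, $\tr K=0$ and $Q\ne0$. Then $m=\mathfrak m(|Q|)$ if and only if the data are the extremal Reissner--Nordstr\"om--AdS data.
\end{theorem}

\section{A nonlinear Schr\"odinger--Lichnerowicz formula}

\subsection{Preliminaries on spinors}
Let $\mathcal S$ be the spinor bundle, doubled as in \cite[Section 3.1]{Ra} when $n$ is odd. It carries a parallel self-adjoint involution $\gamma$ that anticommutes with Clifford multiplication $c_g$. We write $\la\,,\ra$ for the real part of the Hermitian product. Put $\sigma(X)=-ic_g(X)$, which is self-adjoint with $\sigma(X)^2=|X|^2$, and
\[
\D=\sum_j\sigma(e_j)\nabla_{e_j},\qquad L_X=\nabla_X-\sigma(X)\D,\qquad P_X=\nabla_X-\tfrac1n\sigma(X)\D .
\]
For a spinor $\psi=\psi^++\psi^-$, with $\gamma\psi^\pm=\pm\psi^\pm$, set
\[
V=|\psi|^2,\qquad f=\la\gamma\psi,\psi\ra,\qquad z=2|\psi^+||\psi^-|,\qquad Z(X)=\la\sigma(X)\psi,\psi\ra .
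\]
Then $V^2=f^2+z^2$ and $Z=z\hZ$ with $|\hZ|\le1$; we put $\hZ=0$ where $z=0$. The classical identities read
\begin{equation}\label{SL}
\dv Z=2\la\D\psi,\psi\ra,\qquad \dv\la L\psi,\psi\ra=|P\psi|^2-\tfrac{n-1}n|\D\psi|^2+\tfrac14R_gV .
\end{equation}
Along a hypersurface with unit normal $\nu$ and $H=\dv\nu$, we have $L_\nu=\D_\partial-H/2$. Here $\D_\partial$ is the intrinsic Dirac operator, which is self-adjoint and anticommutes with $\sigma(\nu)$.

\subsection{The electric potential}
Fix $a>0$, let $\Phi$ be as in \eqref{ext}, and put $c=\sqrt{(n-2)/n}$. We parametrize $\phi\in(0,\Phi)$ by $\phi=\Phi(1-x^{n-2})$, $0<x<1$, and write $'=d/d\phi$. Define
\begin{gather*}
\zeta=\Phi\Big(\tfrac{n-2}nx^{-2}-\tfrac{2(n-1)}nx^{n-2}+x^{2n-4}\Big)^{1/2},\qquad k=\frac{c\,\Phi(x^{-1}-x^{n-1})}\zeta,\qquad \beta=\frac{x^{n-1}}c,\\
A=\phi\zeta'/\zeta-1,\qquad B=\phi/\zeta,\qquad G=2A+1-B^2 .
\end{gather*}
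These are well defined because $n\Phi^{-2}(\zeta^2-\phi^2)=(n-2)x^{-2}+2x^{n-2}-n>0$.

\begin{lemma}\label{ode}
We have $A>0$, $B^2\le\frac{n-2}{n-1}$, $B^2\le(n-2)G$, and
\begin{equation}\label{ids}
kB=(n-2)\beta(G-A),\qquad n(k^2-1)=(n-2)\beta^2G,\qquad -k'\zeta=\beta A .
\end{equation}
The functions $k\ge1$, $k'$ and $\beta A$ are bounded. As $x\to0$,
\[
\zeta\sim c\Phi/x,\qquad A\sim x^{2-n}/(n-2),\qquad k-1\sim x^n/(n-2),\qquad k'\to0 .
\]
\end{lemma}

\begin{proof}
Direct calculation gives
\begin{gather*}
\zeta\zeta'=\phi+\tfrac\Phi n(x^{-n}-1),\qquad (k\zeta)'=\tfrac c{n-2}\big(x^{1-n}+(n-1)x\big),\\
n\Phi^{-2}\zeta^2A=x^{-n}-(n-1)x^{-2}+n-1-x^{n-2},\qquad n\Phi^{-2}\zeta^2G=2x^{-n}-nx^{-2}+n-2 .
\end{gather*}
The identities \eqref{ids} follow, respectively, by expanding $G-A=\phi(\zeta\zeta'-\phi)/\zeta^2$, $(k\zeta)^2-\zeta^2$, and $-k'\zeta^3=k\zeta\cdot\zeta\zeta'-\zeta^2(k\zeta)'$.

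With $x=e^{-t}$ we have $n\Phi^{-2}\zeta^2A=2e^t\big(\sinh(n-1)t-(n-1)\sinh t\big)>0$. Hence $\zeta$ increases from $0$ to $\infty$ and $B$ decreases. At $x=1$ the function $\zeta^2$ has a double zero, $k$ is smooth, and $B^2\to\frac{n-2}{n-1}$. Thus $G\ge1-B^2\ge\frac1{n-1}$. The asymptotics are read off from the formulas.
\end{proof}

We now make $\phi$ a function of the spinor. If $\psi\ne0$ and $|f|<\Phi$, let $\phi\in(0,\Phi)$ be the unique solution of
\begin{equation}\label{ellipse}
\frac{f^2}{\phi^2}+\frac{z^2}{\zeta(\phi)^2}=1,\qquad\text{and write}\quad f=\phi\cos\vartheta,\quad z=\zeta s,\quad s=\sin\vartheta\ge0 .
\end{equation}
Set $\phi=0$ if $\psi=0$. If $|f|\ge\Phi$, set $\phi=\Phi$, $x=0$, $k=1$ and $k'=0$. Then $\phi$ is continuous and $\phi\le V$. Where \eqref{ellipse} applies we also have $V\le\zeta$, so that everywhere
\begin{equation}\label{xV}
x\le C/(1+V).
\end{equation}
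Differentiating \eqref{ellipse} with $z^2=V^2-f^2$ gives $d\phi=2\la d\psi,\eta\ra$, where
\[
\eta=\frac1{1+As^2}\Big(\frac{BV}\zeta\psi+(1-B^2)\cos\vartheta\,\gamma\psi\Big).
\]
We set $\eta=0$ elsewhere. From this expression,
\begin{equation}\label{eta}
|\eta|^2=\frac{1-(1-B^2)s^2}{(1+As^2)^2}V\le V,\quad \la\sigma(X)\eta,\psi\ra=\frac{BsV\hZ(X)}{1+As^2},\quad \la\eta,\gamma\psi\ra=\frac{V\cos\vartheta}{1+As^2}.
\end{equation}

\subsection{The modified connection}
Let $\Theta$ be a smooth function on $[0,\Phi]$ with $\Theta(0)=0$, $0\le\Theta'\le1$ and $\Theta'(\Phi)=0$. Let $h\ge0$ be the sum of a bounded Lipschitz function on $M$ and a smooth function of $V$ that is constant near $0$ and near $\infty$. Put $W=k'Z-\Theta'E$, where $k,k',\Theta'$ are evaluated at $\phi(\psi)$, and
\begin{align*}
\hn_X\psi&=\nabla_X\psi-\tfrac{k+h}2\sigma(X)\psi-\tfrac12\sigma(X)\sigma(W)\eta+\tfrac{n-1}2W(X)\eta,\\
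\mathcal X&=\tfrac2{n-1}\la L\psi,\psi\ra+(k+h)Z-\Theta(\phi)E .
\end{align*}
The Dirac equation associated with $\hn$ is
\begin{equation}\label{dirac}
\D\psi=F(\psi):=\tfrac n2(k+h)\psi+\tfrac12\sigma(W)\eta .
\end{equation}
We have $|W|\le C+|E|$. Since $k'$ and $\Theta'$ vanish at $\Phi$, the map $F$ is continuous with linear growth, and $\Theta(\phi)$ and $(k+h)Z$ are $C^1$ in $\psi$ with derivative $O(|\psi|)$. If $\varphi$ is a real combination of $\psi^+$ and $\psi^-$, then
\begin{equation}\label{deriv}
2\la\nabla_X\psi,\varphi\ra=2\la\hn_X\psi,\varphi\ra+(k+h)\la\sigma(X)\psi,\varphi\ra-(n-2)\la\eta,\varphi\ra W(X).
\end{equation}

\begin{proposition}\label{formula}
If $\psi\in H^1$ solves \eqref{dirac} on a compact domain, then, in integrated form,
\[
\dv\mathcal X=\tfrac2{n-1}|\hn\psi|^2+\mathcal M+\mathcal P+Z(\nabla h),
\]
where
\[
\mathcal M=\tfrac V{2(n-1)}\big(R_g+n(n-1)-(n-1)(n-2)|E|^2\big)-\Theta(\phi)\dv E,\qquad \mathcal P\ge(h^2+h)V .
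\]
More precisely, where \eqref{ellipse} applies, and with $U=(\beta\hZ-s\Theta'E)/(1+As^2)$,
\begin{multline}\label{P}
\mathcal P=\tfrac{n-2}2V\Big((1-\Theta'^2)|E|^2+\beta^2G(1-|\hZ|^2)+(G+A^2s^2)|U|^2\Big)\\
+\tfrac n2h^2V+hV\big(nk-B\beta|\hZ|^2+B\hZ\cdot U\big).
\end{multline}
\end{proposition}

\begin{proof}
By \eqref{SL},
\[
\dv\mathcal X=\tfrac2{n-1}|P\psi|^2-\tfrac2n|\D\psi|^2+\tfrac{R_gV}{2(n-1)}+2(k+h)\la\D\psi,\psi\ra+2\la\nabla_W\psi,\eta\ra+Z(\nabla h)-\Theta\dv E .
\]
The integrated form of this identity extends from smooth spinors to $H^1$ by density. Now let $\D\psi=F$. Then $\hn_X\psi=P_X\psi+\frac{n-1}2\big(W(X)\eta-\frac1n\sigma(X)\sigma(W)\eta\big)$, so
\begin{gather*}
\tfrac2{n-1}|\hn\psi|^2=\tfrac2{n-1}|P\psi|^2+2\la P_W\psi,\eta\ra+\tfrac{(n-1)^2}{2n}|W|^2|\eta|^2,\\
2(k+h)\la F,\psi\ra+2\la\nabla_W\psi,\eta\ra=2\la P_W\psi,\eta\ra+\tfrac4n|F|^2 .
\end{gather*}
Expanding $|F|^2$ gives the stated identity with
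\[
\mathcal P=\tfrac n2\big((k+h)^2-1\big)V+\tfrac{n-2}2\big(V|E|^2-|W|^2|\eta|^2\big)+(k+h)\la\sigma(W)\eta,\psi\ra .
\]
The lower bound is clear if $\psi=0$ or $|f|\ge\Phi$.

Otherwise \eqref{ids} gives $W=-\beta As\hZ-\Theta'E$. Hence $U_1:=U-\beta\hZ$ equals $sW/(1+As^2)$. By \eqref{eta}, $\la\sigma(W)\eta,\psi\ra=BV\hZ\cdot U_1$ and
\[
\Theta'^2|E|^2-|W|^2|\eta|^2/V=\beta^2A^2s^2|\hZ|^2+2\beta A(1+As^2)\hZ\cdot U_1+(G+A^2s^2)|U_1|^2 .
\]
Add $\frac2{n-2}kB\hZ\cdot U_1=2\beta(G-A)\hZ\cdot U_1$ and $\frac n{n-2}(k^2-1)=\beta^2G$. The coefficient of $\hZ\cdot U_1$ becomes $2\beta(G+A^2s^2)$, and completing the square gives \eqref{P}.

Finally, Lemma \ref{ode} gives $nk-B\beta\ge1$ and $hB|U|\le\frac{n-2}2G|U|^2+\frac12h^2$. Therefore $\mathcal P\ge(h^2+h)V$.
\end{proof}

\section{Proof of the main results}

Replacing $E$ by $-E$, we assume $Q\ge0$. We shall prove that, in every chart and for every $a>0$,
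\begin{equation}\label{goal}
\mathcal D:=m_{(0)}-\Phi Q+\frac{a^n}{n-2}\ge0 .
\end{equation}
Taking $Q_a=Q$, or $a\to0$ if $Q=0$, gives $m_{(0)}\ge\mathfrak m(Q)$. As this holds after every hyperbolic isometry, Theorem \ref{main} follows.

\subsection{The boundary value problem}
Put $\nabla^-_X=\nabla_X-\frac12\sigma(X)$. In the ball model, $(2/(1-|p|^2))^{1/2}(1+\sigma(p))u$ is $\nabla^-$-parallel for each constant spinor $u$. Choose $\gamma u=u$ and $|u|^2=\frac12$, so that $V=\cosh r$, $f=1$ and $Z=dV$. Transplant this spinor to the end and cut it off to obtain $\psi_0$. By \cite{CH} (see also \cite[Proposition 2]{Ra}), the operator $\widehat L=\frac2{n-1}L_\nu+\sigma(\nu)$ satisfies
\begin{equation}\label{mass}
|\nabla^-\psi_0|+|\widehat L\psi_0|=O(e^{(1/2-\tau)r}),\qquad \lim_{r\to\infty}\oint_{S_r}\la\widehat L\psi_0,\psi_0\ra=\omega m_{(0)} .
\end{equation}

Fix a large $r$ and $\delta\in(0,1)$, and require $\Theta'=1$ on $[0,\Phi-1/r]$. Remove from $M$ the part of the end beyond $S_r$, and let $d$ be the distance to $S_r$ in what remains. Define $h_0\ge\delta$ by
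\[
\frac{h_0}{1+h_0}=\frac\delta{1+\delta}e^{d/8},
\]
with $h_0=\infty$ where the right side is at least $1$. Then $|dh_0|\le\frac18(h_0^2+h_0)$. By completeness there is a compact connected domain $\Omega\supset\{h_0<\infty\}$ with $\partial\Omega=S_r\sqcup\partial M\sqcup\Sigma$ and $h_0=\infty$ near $\Sigma$.

Let $\nu$ be the outward normal of $\Omega$, and impose
\begin{equation}\label{bc}
\sigma(\nu)\xi=-\xi\ \text{ on }\partial\Omega,\qquad \xi=\psi-\psi_0 .
\end{equation}
Then $\la\D_\partial\xi,\xi\ra=0$. Since $(1+\sigma(\nu))\psi=(1+\sigma(\nu))\psi_0$,
\begin{equation}\label{Znu}
Z(\nu)\le\min(\cosh r,\,2\cosh r-V)\ \text{ on }S_r .
\end{equation}
On the other components $Z(\nu)=-V$ and
\begin{equation}\label{inner}
\mathcal X(\nu)\le-V\big(h+\tfrac H{n-1}-|E|\big).
\end{equation}

\begin{lemma}\label{exist}
The problem \eqref{dirac}, \eqref{bc} has a solution in $H^1(\Omega)$. Every solution satisfies $\int_\Omega V\le C$, with $C$ independent of $h$.
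\end{lemma}

\begin{proof}
The boundary condition is elliptic \cite{BC}. By the first identity in \eqref{SL}, $\D-1$ with the homogeneous condition and its adjoint are injective, so $\D-1$ is invertible. Let $\mathcal T\varphi$ solve $(\D-1)\psi=F(\varphi)-\varphi$ with \eqref{bc}. This is a continuous compact map of $L^2$.

By \eqref{eta}, $|\la\sigma(W)\eta,\psi\ra|\le BV|W|\le\Phi|W|$. So if $\psi=\lambda\mathcal T\psi$ with $0\le\lambda\le1$, then $\dv Z\ge2V-C$. Integrating gives $2\int V\le\oint_{S_r}\cosh r+C|\Omega|$. Schaefer's theorem \cite[Theorem 11.3]{GT} applies.
\end{proof}

\begin{lemma}\label{bdry}
Uniformly over all $\psi$ satisfying \eqref{bc}, as $r\to\infty$,
\[
\mathcal B_r(\psi):=\oint_{S_r}\Big(\la\widehat L\psi,\psi\ra+(k-1)Z(\nu)-\Theta(\phi)E_\nu+|K|^2V\Big)\le\omega\mathcal D+o(1)-\oint_{S_r}|\xi|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ denote any term bounded by $o(1)(1+\oint|\xi|^2)$. We have $H\to n-1$ and $\oint|\widehat L\psi_0|^2\to0$. So \eqref{mass} gives
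\[
\oint\la\widehat L\psi,\psi\ra=\omega m_{(0)}-2\oint|\xi|^2+\mathcal E .
\]
Also $\oint|K|^2V=\mathcal E$. By \eqref{xV},
\[
(k-1)z\le C(1+V)^{1-n},\qquad 0\le\Theta(\Phi)-\Theta(\phi)\le C(1+V)^{2-n}.
\]
Where $|\xi|\ge|\psi_0|/2$, both quantities are at most $Ce^{-r}|\xi|^2$. Elsewhere $V$ is comparable to $e^r$. As $\tau>1$, it follows that $\oint\Theta(\phi)E_\nu=\omega\Phi Q+\mathcal E$.

Where $e^{-2r/3}\le|\xi|\le|\psi_0|/2$, we have $(k-1)z\le Ce^{-2r}\le Ce^{-2r/3}|\xi|^2$. Where $|\xi|\le e^{-2r/3}$, we have $f\to1$, $z\sim\sinh r$ and $s^2\to1-\Phi^{-2}$ uniformly. There $x\sim c\sqrt{\Phi^2-1}/z=a/z$, so $(k-1)z\sim\frac{a^n}{n-2}\sinh^{1-n}r$. Thus $\oint(k-1)Z(\nu)\le\frac{\omega a^n}{n-2}+\mathcal E$.
\end{proof}

\subsection{The maximal case: proof of Theorem \ref{rigid}}
Suppose $\tr K=0$ and $\partial M=\emptyset$. Then \eqref{dec} gives
\begin{equation}\label{Mpos}
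\mathcal M\ge\tfrac V{2(n-1)}|K|^2+(V-\phi)|\dv E|\ge0 .
\end{equation}
Take $\delta=e^{-2nr}$ and $h=\min(h_0,\ell)$, where $\ell\ge1$ is so large that \eqref{inner} is non-positive on $\Sigma$. We have $|Z(\nabla h)|\le\mathcal P/8$. Proposition \ref{formula} and Lemmas \ref{exist} and \ref{bdry} give a solution with
\begin{equation}\label{maxest}
\int_\Omega\Big(\tfrac2{n-1}|\hn\psi|^2+\mathcal M+\tfrac78\mathcal P\Big)+\oint_{S_r}|\xi|^2\le\omega\mathcal D+o(1).
\end{equation}
This proves \eqref{goal} for such data.

Now assume $m=\mathfrak m(Q)$ with $Q>0$. Choose the chart and $a$ so that $\mathcal D=0$. Let $\psi_j$ be the solutions for radii $r_j\to\infty$. The left side of \eqref{maxest} tends to zero, and $h\to0$ locally uniformly.

\emph{Passing to the limit.} By \eqref{ids} and \eqref{eta}, $|k'Z||\eta|\le\beta\sqrt A\,|\psi|\le Cx^{n/2}|\psi|$. Using \eqref{xV} and \eqref{mass}, we get on $\{r_0\le r\le r_j\}$
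\[
|\nabla^-\xi_j|\le|\hn\psi_j|+Ce^{-r/2}|\xi_j|+Ce^{(1-n)r/2}.
\]
Moreover
\[
\dv\big(e^{-r/2}|\xi_j|^2\nabla r\big)\ge e^{-r/2}\Big(\big(n-\tfrac52-o(1)\big)|\xi_j|^2-3|\xi_j||\nabla^-\xi_j|\Big).
\]
For large fixed $r_0$, integration bounds $\int_{\{r_0\le r\le r_j\}}e^{-r/2}|\xi_j|^2$ uniformly. On compact sets $|\nabla\psi_j|\le|\hn\psi_j|+C|\psi_j|$, so the $L^2$ bound propagates to every compact set.

A subsequence therefore converges, weakly in $H^1_{loc}$ and a.e., to a spinor $\psi$. It satisfies $|\nabla\psi|\le C|\psi|$ locally, and uniformly on the end. Also $e^{-r/4}\xi\in L^2$ on the end. Consequently:
\begin{itemize}
\item $\psi$ is locally Lipschitz and nowhere zero;
\item $e^{-r/2}|\xi|\to0$ uniformly;
\item $e^{r/2}|\xi|\to0$, and hence $f\to1$ and $\phi\to\Phi$, along some sequence of points going to infinity.
\end{itemize}
On the non-empty open set $\mathcal U=\{|f|<\Phi\}$ we obtain $\hn\psi=0$ and $\mathcal M=\mathcal P=0$, now with $h=0$ and $\Theta(\phi)=\phi$. In particular $\psi$ is smooth there.

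\emph{The local structure.} By \eqref{P}, on $\mathcal U$ we have $z>0$, the field $\mathbf n=\hZ$ has unit length, and $E=(\beta/s)\mathbf n$. Thus $W=-(1+As^2)E$. Since $\phi<V$, \eqref{Mpos} gives $K=0$ and $\dv E=0$. From \eqref{deriv}, \eqref{eta} and \eqref{ids},
\[
df=(n-2)V\cos\vartheta\,E,\qquad d\phi=(n-2)VE .
\]
So $\cos\vartheta=f/\phi$ is locally constant. On each component of $\mathcal U$ we then have $|f|\le\Phi|\cos\vartheta|<\Phi$. Hence $\mathcal U=M$, and the behaviour at infinity gives $\cos\vartheta=1/\Phi$. Setting $\rho=a/x$, we find
\[
V^2=f^2+s^2\zeta^2=V_a(\rho)^2,\qquad E=Q\rho^{1-n}\mathbf n,\qquad \nabla\rho=V\mathbf n .
\]
The equality $|Z|=z$ means that $\sigma(\mathbf n)$ preserves the real span of $\psi^+$ and $\psi^-$. For $X,Y\perp\mathbf n$, the quantity
\[
(\nabla_XZ)(Y)=kVg(X,Y)+\la\sigma(Y)\sigma(X)\sigma(W)\eta,\psi\ra
\]
is therefore a multiple of $g(X,Y)$. So the level sets of $\rho$ are umbilic. Their mean curvature is $(n-1)V/\rho$, because $\dv E=0$. By completeness,
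\[
M=(a,\infty)\times\Sigma_0,\qquad g=V_a^{-2}d\rho^2+\rho^2g_0 .
\]

Finally, $\rho/\sinh r\to1$ and $\mathbf n-\nabla r\to0$ uniformly. For large $r$, the flow of $\mathbf n$ crosses $S_r$ only outwards. The projection $S_r\to\Sigma_0$ is thus an injective local diffeomorphism, hence a diffeomorphism. It pulls $g_0$ back to metrics converging uniformly to $\check h$. So $(\Sigma_0,g_0)$ is the unit sphere. \qed

\subsection{The general case: proof of Theorem \ref{main}}
We keep $a$, $r$, $\delta$, $\Theta$, $h_0$ and $\Omega$ fixed until the last line of the proof.

\subsubsection*{Step 1. Warped graphs}
For smooth functions $y$ and $N>0$, put
\begin{gather*}
\bar g=g+N^2dy^2,\qquad \Gamma=(1+N^2|dy|_g^2)^{1/2},\qquad w=N\nabla y/\Gamma,\qquad \bar E=E/\Gamma,\\
\mathcal A=\Gamma^{-1}(N\nabla^2y+dN\otimes dy+dy\otimes dN),\qquad p=\mathcal A-K,\qquad q=p(w,\cdot),\qquad T=\tr_{\bar g}p .
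\end{gather*}
From now on, unmarked norms, divergences and integrals refer to $\bar g$. The generalized Schoen--Yau identity of Bray and Khuri \cite{BK} is
\begin{multline*}
R_{\bar g}=2(\mu-J(w))+(n-1)(n-2)|E|_g^2+|p|^2+2|q|^2\\
-\tfrac2N\dv(Nq)+2w(T)+T^2+2T\tr_gK .
\end{multline*}
It holds in every dimension. For $K=\mathcal A$ it is the constraint identity of the graph in $-N^2dt^2+\bar g$. The general case follows by subtraction, since the symmetrized $g$-derivative of $N\Gamma w$ is $N\Gamma\mathcal A$.

We have $|\bar E|\le|E|_g$, $\dv\bar E=\Gamma^{-1}\dv_gE$ and $|w|_g^2+\Gamma^{-2}=1$. Let $\mathfrak d\ge0$ be the amount by which \eqref{dec} fails; it is introduced because we shall modify the data. The term $\mathcal M$ for $(\bar g,\bar E)$ then satisfies
\begin{equation}\label{Mbar}
(n-1)\mathcal M\ge V\Big(\tfrac12|p|^2+|q|^2-\tfrac1N\dv(Nq)+w(T)-|T\tr_gK|-\mathfrak d\Big).
\end{equation}

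Suppose $y=T=0$ on $S_r$. There $\bar\nu=\nu/\Gamma$, $\bar H=H/\Gamma$ and $\bar g(\bar E,\bar\nu)=E_\nu$. The equation $T=0$ reads $\Gamma^{-2}p(\nu,\nu)=\tr_{S_r}K-w_\nu H$. Hence
\begin{equation}\label{yau}
\bar H-q(\bar\nu)=\Gamma(H-w_\nu\tr_{S_r}K)\ge\sqrt{H^2-(\tr_{S_r}K)^2}\ge H-(n-1)|K|_g^2 .
\end{equation}

\subsubsection*{Step 2. Parameters}
Add to $K$ small multiples of $\mp g$, cut off near $\partial M$, keeping $\mathfrak d\le\delta/8$. Add also a large multiple of $-g$, cut off near $\Sigma$ inside $\{h_0=\infty\}$. In this way $\partial\Omega\setminus S_r=\partial_+\sqcup\partial_-$, with $\theta_\pm\le-3\delta_1$ on $\partial_\pm$ for some $\delta_1\in(0,\frac12)$. Put $T_0=1+n\sup_\Omega|K|_g$.

For a spinor $\psi$, write $v=|\psi|$ and
\[
dv=Y_0+Y,\qquad Y_0=\frac{kZ-(n-2)\la\eta,\psi\ra W}{2v},
\]
with $Y_0=0$ where $v=0$. Fix $C_0\ge1$ such that $|Y_0|\le C_0v$ whenever $|\bar E|\le2\sup_\Omega|E|_g$, and put $C_1=25C_0^2$. Let $\kappa>0$ be small in terms of $n,\delta,T_0,C_0$, as required in Step 5. Make the following choices in order.
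\begin{itemize}
\item[(a)] Choose $\Lambda>1$ and a smooth $h_2(V)\in[0,C_1]$ with $|V\,dh_2/dV|\le\kappa$. We require $h_2=0$ on $[\delta/C_1,2\cosh r]$ and $h_2=C_1$ for $|\log V|\ge\Lambda-1$.
\item[(b)] Put $h_1(T)=8T_0|T|/(1-|T|/\delta_1)$, and $h_1=\infty$ for $|T|\ge\delta_1$. Choose $\varepsilon>0$ with $\varepsilon e^\Lambda|dh_1/dT|\le\frac18(h_1^2+\delta)$.
\item[(c)] Choose $\Lambda_1$ so that $|dy|_g\ge\Lambda_1$ and $N\ge e^{-\Lambda}$ imply $|w|_g^2\ge\frac12$ and $\varepsilon|w|_g|dy|_g\ge C_1$. Choose $\Lambda_2$ and a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\Lambda_1]$ and to $0$ on $[\Lambda_2,\infty)$, with $|t\,d\chi/dt|\le\kappa/\Lambda$.
\item[(d)] Near $\partial_\pm$ write $g=dt^2+g_t$, where $t$ is the distance to the boundary. Fix $\lambda$ with $(n-1)\lambda>3T_0+\sup_{\partial_\pm}|H|$. For small $t_0$, replace $g$ by $dt^2+e^{2\alpha(t)}g_t$. Here $-\lambda\le d\alpha/dt\le0$, with $d\alpha/dt=-\lambda$ where $T_0-t/t_0\ge2\delta_1$, and $\alpha=0$ where $T_0-t/t_0\le\delta_1$.
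\end{itemize}
Note that $0\le\alpha=O(t_0)$, so the bounds on $K$ and $E$ used above persist. We keep the name $g$ for the modified metric.

\subsubsection*{Step 3. The Jang equation}
For a smooth function $u$ with $|u|\le\Lambda$, consider
\begin{equation}\label{jang}
T=\varepsilon y,\qquad N=\exp\big(\chi(|dy|_g)\,u\big),\qquad y|_{S_r}=0,\quad \varepsilon y|_{\partial_\pm}=\pm T_0 .
\end{equation}

\begin{lemma}\label{janglem}
If $t_0$ is small, \eqref{jang} has a unique smooth solution, which depends smoothly on $u$. We have $|T|\le T_0$, and $|dy|_g$ is bounded independently of $u$. Moreover $|T|\ge\delta_1$ on the support of $\alpha$.
\end{lemma}

\begin{proof}
This is a quasilinear equation for $y$. Its principal coefficients are $N/\Gamma$ orthogonally to $\nabla y$, and at least $(1-2\kappa)N/\Gamma^3$ along $\nabla y$. So it is elliptic and obeys the comparison principle. For $|dy|_g\ge\Lambda_2$ it is the ordinary capillary Jang equation.

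Multiply $K$ and the boundary values by a parameter in $[0,1]$. The maximum principle gives $|\varepsilon y|\le T_0$. Let $t$ be the distance to a boundary component, and $H_t$ the mean curvature of its level sets with respect to $\nabla t$. For a linear function of $t$ with slope $\pm l$, where $l\ge\Lambda_2$,
\begin{equation}\label{steep}
T=\pm|w|_gH_t-\tr_{g_t}K-\Gamma^{-2}K(\nabla t,\nabla t).
\end{equation}
On every boundary component, $-H_0>|\tr_{g_0}K|+|\varepsilon y|$. So sufficiently steep linear functions are upper and lower barriers. This bounds $|dy|_g$ on $\partial\Omega$.

At an interior maximum of $|dy|_g$ exceeding $\Lambda_2$, we have $N=1$ nearby. Differentiating the equation as in \cite[Section 4]{SY} gives $\varepsilon|dy|_g\le C$, with $C$ depending only on $g$ and $K$. None of these bounds involves $u$. Higher estimates follow from \cite[Theorem 13.7]{GT} and Schauder theory. The linearization is invertible because $\varepsilon>0$. The continuity method now gives existence and smooth dependence.

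Near $\partial_+$, put $\varepsilon\underline y=T_0-t/t_0$ for $0\le t\le2T_0t_0$. Then $\underline y\le y$ at both ends of this interval. By \eqref{steep}, as $t_0\to0$,
\[
T[\underline y]=-\theta_+-(n-1)\,d\alpha/dt+o(1)>\varepsilon\underline y,
\]
where $\theta_+$ is the expansion of $\partial_+$ before the change (d). Hence $y\ge\underline y$, which gives the last claim. For $\partial_-$, replace $(K,y)$ by $(-K,-y)$.
\end{proof}

Fix such a $t_0$. All the metrics $\bar g$ are now uniformly equivalent to $g$.

\subsubsection*{Step 4. Coupling with the spinor}
Choose a sequence, starting with $0$, that is $C^1$-dense among smooth functions with $|u|\le\Lambda$. Let $\mathscr U_j$ be the convex hull of its first $j$ terms. Put
\[
h=\min\big(\ell_j,\,h_0+h_1(T)\big)+h_2(V).
\]
The first summand equals $\ell_j$ near $\partial_\pm$, and wherever $\mathfrak d>\delta/8$. We choose $\ell_j\ge8(T_0^2+\sup\mathfrak d)$ so large that the field
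\[
\mathcal X'=\mathcal X+\tfrac V{n-1}q,
\]
with $\mathcal X$ built from $(\bar g,\bar E)$, has non-positive flux through $\partial_\pm$ for all $u\in\mathscr U_j$. This is possible by \eqref{inner} and the compactness of $\mathscr U_j$.

Identify the spinor bundles of $g$ and $\bar g$ through the symmetric isometry of the tangent bundles. As $y$ is locally constant on $\partial\Omega$, this preserves $\D_\partial$ and the condition \eqref{bc}.

We claim that there are $u\in\mathscr U_j$ and a solution $\psi$ of \eqref{dirac}, \eqref{bc} for $(\bar g,\bar E)$ such that $u$ minimizes
\[
\mathcal J(u')=\int_\Omega\big|dv-\tfrac12\chi v\,du'\big|^2,\qquad u'\in\mathscr U_j .
\]
Here $v$, $\chi=\chi(|dy|_g)$ and $\bar g$ are held fixed.

To see this, give the span of $\mathscr U_j$ a Euclidean structure, and let $\Pi$ be the nearest-point projection onto $\mathscr U_j$. Given $(\varphi,u)$ in the product of $L^2$ with this span, first replace $u$ by $\Pi u$ and solve \eqref{jang}. Let $\psi=\mathcal T\varphi$ be as in Lemma \ref{exist}, for the resulting data. Send $(\varphi,u)$ to $(\psi,\Pi(u-\operatorname{grad}\mathcal J(u)))$. This map is continuous and compact. Since $0\in\mathscr U_j$, the bound of Lemma \ref{exist} allows us to apply Schaefer's theorem again. At a fixed point, $u$ minimizes the convex function $\mathcal J$. The claim follows, and $\int V\le C$ independently of $j$.

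By \eqref{Znu} and (a), $hZ(\nu)\le\delta(\cosh r+1)$ on $S_r$. So \eqref{yau} and Lemma \ref{bdry} give
\begin{equation}\label{upper}
\oint_{\partial\Omega}\mathcal X'(\bar\nu)\le\mathcal K:=\omega\mathcal D+o(1)+\delta(\cosh r+1)|S_r|,
\end{equation}
where $o(1)$ depends only on $r$.

\subsubsection*{Step 5. The integral inequality}
Put
\[
\mathcal R=dv-\tfrac12\chi v\,du,\qquad \mathcal Q=2|\hn\psi|^2+\tfrac32h^2V .
\]
By \eqref{deriv}, $|Y|\le|\hn\psi|+hv/2$, and hence $|Y|^2\le\frac23\mathcal Q$.

We have $|dT|\le\varepsilon/N\le\varepsilon e^\Lambda$. Our choices therefore give
\[
|d(h-h_2)|\le\tfrac18h^2+\tfrac14h,\qquad T_0|T|+\mathfrak d\le\tfrac14h .
\]
Proposition \ref{formula} and \eqref{Mbar} yield
\[
(n-1)\dv\mathcal X'\ge\mathcal Q+V\big(h+\tfrac12|p|^2+w(T)\big)-(n-1)\kappa|dV|+V|q|^2+\la q,\,2v\mathcal R-Vu\,d\chi\ra .
\]

To estimate $u\,d\chi$, we use the identity
\[
\mathcal A(w,\cdot)=|w|_g^2\,\big(d\log|dy|_g+d\log N\big)+w(\log N)\,g(w,\cdot).
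\]
Where $d\chi\ne0$ we have $|w|_g^2\ge\frac12$, so $|d\log|dy|_g|\le2(|q|+T_0+|d\log N|)$. Since $d\log N=\chi\,du+u\,d\chi$, choice (c) gives, for $\kappa\le\frac14$,
\begin{equation}\label{dchi}
|u\,d\chi|\le4\kappa\big(|q|+T_0+|\chi\,du|\big).
\end{equation}
Also $v|\chi\,du|\le2(|\mathcal R|+|Y|+C_0v)$ and $|dV|\le2v(|Y|+C_0v)$. Completing the square in $q$, the last three terms of the inequality above are at least
\[
-(1+C\kappa)|\mathcal R|^2-C\kappa(V+|Y|^2),\qquad C=C(n,T_0,C_0).
\]
We take $\kappa$ so that $C\kappa\le\min(\frac1{10},\frac\delta2)$. Since $h\ge\delta$, \eqref{upper} then gives
\begin{equation}\label{key}
(n-1)\mathcal K\ge\int_\Omega\Big(\tfrac9{10}\mathcal Q+\tfrac12V|p|^2+V\big(\tfrac12h+w(T)\big)-\tfrac{11}{10}|\mathcal R|^2\Big).
\end{equation}
Here $w(T)=\varepsilon|w|_g|dy|_g\ge0$.

\subsubsection*{Step 6. The limit $j\to\infty$}
We attach an index $j$ to the objects just constructed. Comparing $u_j$ with $0$ gives
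\[
\int|\mathcal R_j|^2\le\int|dv_j|^2\le\tfrac{11}{10}\int|Y_j|^2+11C_0^2\int V_j .
\]
Since $\frac{121}{100}\cdot\frac23<\frac9{10}$, \eqref{key} bounds $\int(\mathcal Q_j+V_j|p_j|^2)$ uniformly. By \eqref{dchi}, $v_j\,dN_j$ is bounded in $L^2$, and then so is $v_j\nabla^2y_j$. The spin connections of $\bar g_j$ and $g$ differ by $O(|dN_j|+|\nabla^2y_j|)$. Hence $\psi_j$, $v_jN_j$ and $v_j\,dy_j$ are bounded in $H^1(\Omega,g)$.

Pass to a subsequence. Then $\psi_j\to\psi$ in $L^2$ and a.e., and $v_j\rightharpoonup v=|\psi|$ in $H^1$. Moreover $N_j$ and $dy_j$ converge a.e.\ on $\{v>0\}$. On that set we write $\bar g,\chi,dy,Y_0,Y$ for the limiting objects. The forms $Y_{0,j}$ and $\chi_jv_j\,du'$, for fixed $u'$, converge strongly in $L^2$, with limit zero on $\{v=0\}$.

Let $u'\in\bigcup_i\mathscr U_i$. For large $j$, minimality gives
\[
\int|\mathcal R_j|^2\le\int\big|Y_j+(Y_{0,j}-\tfrac12\chi_jv_j\,du')\big|^2 .
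\]
The bracket converges strongly and $Y_j$ converges weakly. Therefore
\begin{equation}\label{weak}
\limsup_j\int\big(|\mathcal R_j|^2-|Y_j|^2\big)\le\int_{\{v>0\}}\Big(\big|dv-\tfrac12\chi v\,du'\big|^2-|Y|^2\Big).
\end{equation}
By density, this holds for all smooth $u'$ with $|u'|\le\Lambda$.

Choose a smooth function $\Psi$ with $\Psi(0)=0$ and $0\le\Psi'\le1$, such that $\Psi'=1$ on $[1-\Lambda,\Lambda-1]$ and $\Psi'=0$ outside $[-\Lambda,\Lambda]$. We claim that there are admissible $u'$ with $\frac12v\,du'\to\Psi'(\log V)\,dv$ in $L^2$. This is a density property of the kind studied in \cite{RZ}; here is a direct proof.

Extend $v\ge0$ across the boundary and split it by a partition of unity. Convolve each piece, at scale $t$, with the even kernel proportional to $\exp(-\sqrt{1+|\cdot|^2})$, and multiply by a cut-off equal to $1$ near its support. The sum $v_t\ge0$ is smooth and satisfies
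\[
v_t\to v\ \text{ in }H^1,\qquad \|v_t-v\|_{L^2}=o(t),\qquad |dv_t|\le C(1+v_t)/t .
\]
Take $u'=\Psi(2\log v_t)$. Then $\frac12v_t\,du'=\Psi'(2\log v_t)\,dv_t$ has the required limit. Also $|du'|\le C/t$, so $(v-v_t)\,du'\to0$ in $L^2$. This proves the claim.

We may therefore replace $dv-\frac12\chi v\,du'$ in \eqref{weak} by $(1-\chi\Psi'(\log V))\,dv$. The factor lies in $[0,1]$ and vanishes outside
\[
\mathcal O=\{v>0\}\cap\big(\{|\log V|>\Lambda-1\}\cup\{|dy|_g>\Lambda_1\}\big).
\]
Using $|dv|^2\le\frac{11}{10}|Y|^2+11C_0^2V$ and the lower semicontinuity of $\int|Y_j|^2$, we obtain
\[
\limsup_j\int\Big(|\mathcal R_j|^2-\tfrac{11}{10}|Y_j|^2\Big)\le11C_0^2\int_{\mathcal O}V .
\]
By (a) and (c), at almost every point of $\mathcal O$ we have $\frac12h+w(T)\ge C_1/2$ for large $j$. Since $\frac9{10}\mathcal Q_j\ge\frac{121}{100}|Y_j|^2$, inequality \eqref{key} and Fatou's lemma give
\[
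(n-1)\mathcal K\ge\Big(\tfrac{25}2-\tfrac{121}{10}\Big)C_0^2\int_{\mathcal O}V\ge0 .
\]
Let $\delta\to0$ and then $r\to\infty$ in the definition of $\mathcal K$. This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\end{document}
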